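\documentclass{amsart}

\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{qn}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\til}{\widetilde}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Ra}{\longrightarrow}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Complexification of aspherical manifolds]{Large fundamental groups and complexification of aspherical manifolds}
\author{Claude}
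\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a closed aspherical manifold admits a good complexification if and only if it is diffeomorphic to a flat manifold, and that the complexification is then unique. This answers Totaro's question for aspherical manifolds of every dimension, with no assumption on the fundamental group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth manifold. A smooth real affine variety $U$ is called a {\bf good complexification} of $M$ if $U(\R)$ is diffeomorphic to $M$ and is a deformation retract of $U(\C)$. Totaro \cite{tot} asked whether the manifolds having a good complexification are exactly those having a metric of non-negative sectional curvature; see \cite{song} for a recent discussion. By the Cheeger--Gromoll theorem \cite{cg}, a closed aspherical manifold of non-negative curvature is flat. For aspherical manifolds the question is therefore whether only the flat ones have good complexifications.

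Kulkarni \cite{kul} and Totaro \cite{tot} found obstructions involving the rational cohomology and the characteristic numbers of $M$. Biswas and Mj \cite{bm} answered the question in dimension three, using geometrization and the largeness of $3$-manifold groups. Biswas, Mj and Parameswaran \cite{bmp} showed that a finite cover of $M$ fibers over a torus, with a fiber whose virtual first Betti number is zero. The arguments of \cite{bm,bmp} start from a finite cover with positive first Betti number. In higher dimensions an aspherical manifold need not have such a cover, and its fundamental group need not even be residually finite \cite{mess}. We settle the aspherical case in general.

\begin{theorem}[{See Theorem \ref{flat}}]\label{flat0}
A closed aspherical $n$-manifold $M$ admits a good complexification if and only if it is diffeomorphic to a flat manifold. The good complexification is then unique up to isomorphism, and it is a finite \'etale quotient of $(\C^\ast)^n$.
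\end{theorem}

The statement is in the smooth category, so exotic tori are excluded as well. The proof needs less than asphericity: it suffices that $M$ admit a map of odd degree to a closed aspherical manifold.

We deduce Theorem \ref{flat0} from a statement about complex varieties. Call a quotient $\Gamma$ of $\pi_1(U)$ {\bf large at $x\in U$} if the normalization of every closed irreducible curve through $x$ has infinite fundamental group image in $\Gamma$. This is largeness in the sense of Koll\'ar \cite{kol}, and is different from the group-theoretic notion used in \cite{bm}.

\begin{theorem}[{See Theorem \ref{torus}}]\label{torus0}
Let $U$ be a smooth complex affine variety of dimension $n$ that is homotopy equivalent to a closed $n$-manifold. Suppose that $\pi_1(U)$ has a torsion-free quotient of finite cohomological dimension that is large at some point. Then $U$ has a finite \'etale cover isomorphic to $(\C^\ast)^n$.
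\end{theorem}

The real structure is used only to verify largeness (Section \ref{real}). The principle behind Theorem \ref{torus0} is that an infinite cover of a closed $n$-manifold has no $n$-th homology with any local coefficients. Against this we prove that largeness always produces, on some cover of $U$, a holomorphic $n$-form with unitary coefficients and a non-zero period (Theorem \ref{period}).

The difficulty lies in the loops around the boundary divisors that have infinite order in $\Gamma$. Standard $L^2$ methods give $n$-forms with arbitrarily small fractional poles along these divisors (Section \ref{slow}), but such forms can be exact, as $z^{-\epsilon}dz/z$ is. We deal with this by passing to covers on which more and more boundary loops become central. When this process stops, the fractional poles can be converted into logarithmic ones (Sections \ref{cusps} and \ref{periods}).

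The main tools that we borrow are:
\begin{enumerate}
\item Koll\'ar's Shafarevich map \cite{kol}.
\item The $L^2$ estimates for $\dbar$ of H\"ormander and Demailly \cite{dem}.
\item The Gabber--Loeser theorem on perverse sheaves on a torus \cite{gl,lmw}.
\end{enumerate}
Proposition \ref{exist} is a logarithmic analogue of Takayama's non-vanishing theorem \cite{tak} for projective varieties with large fundamental group. The use of subspaces of finite codimension in a space of sections on an infinite cover comes from \cite{tak} and from Napier--Ramachandran \cite{nr}. Limits of unitary representations are used as in Mok \cite{mok} and Shalom \cite{sha}. Hilbert space coefficients also play a central role in the recent preprint \cite{oai} on compact K\"ahler manifolds, whose results are not needed here.

\section{Preliminaries}

Throughout, $U$ is a smooth connected complex affine variety of dimension $n\geq 1$, and $\Gamma$ is a quotient of $\pi_1(U)$ with Galois cover $\til U$. For a subgroup $\Lambda\subset\Gamma$ we write $Z=Z_\Lambda=\Lambda\backslash\til U$. It is a Stein manifold.

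\subsection{The Shafarevich map}

\begin{theorem}[{\cite[Theorem 4.1]{kol}}]\label{shaf}
There is a dominant rational map $U\dashrightarrow Y$ with irreducible general fiber, unique up to birational equivalence of $Y$, with the following property. A closed irreducible subvariety through a very general point is contracted if and only if the fundamental group of its normalization has finite image in $\Gamma$.
\end{theorem}

In particular, if $\dim Y=n$, then $\Gamma$ is large at a very general point.

\subsection{Models and cusps}

A {\bf model} of $U$ is a smooth projective variety $X\supset U$ such that $D=X\setminus U=\bigcup D_i$ has simple normal crossings and some divisor $\sum m_iD_i$ with integers $m_i\geq1$ is ample. Write $L={\mathcal O}(\sum m_iD_i)$. A positively curved metric on $L$ gives a function $\rho\geq 1$ on $U$ such that $\rho+\sum m_i\log|z_i|^2$ is smooth, where $z_i$ are local equations of the $D_i$, and such that $\omega=\sqrt{-1}\,\partial\dbar\rho$ is a K\"ahler form on $X$.

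We fix one model and consider only its {\bf refinements}. These are the toroidal modifications given by projective regular subdivisions of the cone complex of $D$ \cite{kkms}. They are again models. The functions $\rho$ of any two of them have bounded ratio, and $K_X+D$ is preserved under pullback.

The pointwise norm $|u|$ of an $n$-form is always taken with respect to a smooth metric on $K_X+D$. Thus a bounded holomorphic $n$-form on $U$ is a form with logarithmic poles. Let $d\mu$ be the corresponding measure, so that $|u|^2d\mu$ is the intrinsic volume form of $u$. Near a point where $D=\{z_1\cdots z_r=0\}$, it is comparable to Lebesgue measure divided by $|z_1\cdots z_r|^2$.

Let $S$ be a closed connected stratum of $D$, and let $S^\circ$ be its open part. The intersection of $U$ with a regular neighborhood of $S$ is homotopy equivalent to the normal torus bundle of $S^\circ$. A connected component of its preimage in $Z$ is a {\bf cusp} of $Z$ over $S$. The cusp is {\bf finite} if it has finite degree over its image. Every cusp carries a copy of the cone of $S$. A rational ray in the interior of this cone defines a cusp of the same degree over a divisor of a refinement.

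Consider a connected component of the preimage in $Z$ of a punctured coordinate polydisk of $X$. If it has finite degree, it is a quotient of the cover $z_i=w_i^e$, $i\leq r$, by a finite abelian group. We call the polydisk with coordinates $w_1,\ldots,w_r,z_{r+1},\ldots,z_n$ a {\bf Kummer chart}. Adjoining the quotients of all Kummer charts to $Z$ gives a normal complex space $Z^+$, which depends on the model. A finite cusp corresponds to a compact boundary stratum of $Z^+$.

A boundary divisor $C$ of $Z^+$ is called {\bf finite} if it comes from a finite cusp. In that case $\Lambda_C\subset\Lambda$ denotes the image of the fundamental group of the cusp, and $\mu_C\in\Lambda_C$ denotes the loop around $C$. The cusp is homotopy equivalent to an oriented circle bundle with fiber $\mu_C$, so $\mu_C$ is central in $\Lambda_C$.

\subsection{Flat Hilbert bundles}

A unitary representation $V$ of $\Lambda$ on a Hilbert space defines a flat bundle on $Z$. Let $f$ be a holomorphic section, or a holomorphic $V$-valued $n$-form, with $|f|=O(e^{c\rho})$ for some $c$. For a boundary divisor $C$ of $Z^+$, let $\ord_Cf$ be the largest real number $a$ such that $|f|=O(|z|^a)$ near a general point of $C$, where $z$ is a local equation of the image of $C$ in $X$. This is a generic Lelong number of $\log|f|$.

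On a Kummer chart, the monodromies of $V$ can be written as $\exp(2\pi\sqrt{-1}A_i)$ with commuting bounded self-adjoint operators $A_i$. The spectral measure of $A_i$ can be placed in any prescribed interval $[c_i,c_i+1)$. In a flat frame, and a logarithmic frame of $K_X$ if $f$ is a form, we have
\begin{equation}\label{frame}
f\,=\,w^Ah,\qquad w^A=\textstyle\prod_i w_i^{A_i},
\end{equation}
with $h$ single-valued. Laurent expansion gives the following criterion:
\begin{equation}\label{window}
h \text{ is holomorphic along } w_i=0 \iff |f|=O(|w_i|^{c_i}) \text{ at its general points.}
\end{equation}

Given unitary representations $V_k$ of $\Lambda$, their ultraproduct $V$ along a fixed non-principal ultrafilter is a unitary representation. By the Cauchy estimates, a locally uniformly bounded sequence of holomorphic $V_k$-valued sections defines a holomorphic $V$-valued section. We call it the {\bf limit} of the sequence.

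\subsection{$L^2$ estimates}

\begin{theorem}[\cite{dem}]\label{horm}
Let $\psi$ be a plurisubharmonic function on $Z$ with $\sqrt{-1}\,\partial\dbar\psi\geq c\,\omega$, where $c>0$. For every $\dbar$-closed $(n,1)$-form $\theta$ for which the right-hand side below is finite, there is an $n$-form $v$ with $\dbar v=\theta$ and
$$
\int_Z|v|^2e^{-\psi}d\mu\,\leq\,c^{-1}\int_Z|\theta|^2e^{-\psi}d\mu\, .
$$
Here the $(0,1)$-part of $\theta$ is measured with $\omega$.
\end{theorem}

The same holds with coefficients in a closed $\Lambda$-invariant subspace of $\ell^2\Gamma$: solve countably many scalar equations on $\til U$ and project. We also use the mean value inequality on polydisks with radii $|z_i|/2$. For holomorphic $u$ it gives
\begin{equation}\label{mean}
|u|^2\,\leq\,C_\epsilon\, e^{\epsilon\rho}\int_Z|u|^2e^{-\epsilon\rho}d\mu\, .
\end{equation}

For $x\in U$ let $Z_x$ be the fiber of $Z$ over $x$. Let $H_d$ be the Banach space of holomorphic functions $f$ on $Z$ with
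$$
\|f\|^2\,=\,\sup_{x\in U}\ e^{-d\rho(x)}\sum_{y\in Z_x}|f(y)|^2\,<\,\infty\, .
$$
The spaces $\ell^2(Z_x)$ form a flat Hilbert bundle on $U$. Using the frames \eqref{frame} on $X$, with $e=1$ and $c_i=0$, extend it to a holomorphic Hilbert bundle $\cE$ on $X$. By \eqref{window} we have $H_d=H^0(X,\cE\otimes L^d)$.

\begin{lemma}\label{interp}
For all large $d$, the evaluation map $H_d\to(\cE\otimes L^d)_x$ is surjective for every $x\in X$. For $x\in U$, it has a linear right inverse taking $c\in\ell^2(Z_x)$ to a function $f$ with $f|_{Z_x}=c$ and
$$\|f\|^2\,\leq\, C\,e^{-(d-1)\rho(x)}\|c\|^2\, ,$$
where $C$ is independent of $x$.
\end{lemma}

\begin{proof}
Give $\cE$ a smooth Hermitian metric. Its curvature is bounded in operator norm because $X$ is compact. The Bochner--Kodaira identity does not depend on the rank. Hence the usual $L^2$ proof that a high twist by $L$ is globally generated, using a weight with a logarithmic pole at $x$, applies to $\cE$. By compactness there are right inverses that are uniformly bounded for the smooth metric. Finally, the flat norm is at most a constant times the smooth norm, and the smooth norm is at most a constant times $\prod|z_i|^{-1}\leq Ce^{\rho/2}$ times the flat norm.
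\end{proof}

\section{Good complexifications and largeness}\label{real}

Suppose that $U$ is a good complexification of $M$, with complex conjugation $\sigma$. Since $\sigma$ fixes $M$ pointwise, it acts trivially on $\pi_1(U)=\pi_1(M)$.

\begin{prop}\label{large}
Let $\Gamma$ be a torsion-free quotient of $\pi_1(M)$ such that the fundamental class of $M$ has non-zero image in $H_n(\Gamma,\Z/2\Z)$. Then $\Gamma$ is large at a very general point of $U$.
\end{prop}

\begin{proof}
Let $U\dashrightarrow Y$ be the map of Theorem \ref{shaf}, and suppose that $m=\dim Y<n$. By uniqueness, the subfield $\C(Y)\subset\C(U)$ is stable under $\sigma$. So we may take $Y$ smooth and projective, with $Y$ and the map defined over $\R$. After a further real modification of $Y$, the closure $G\subset U\times Y$ of the graph is flat over $Y$ \cite{rg}. Its image $Y^+\subset Y$ is open.

Choose dense Zariski open subsets $G_0\subset G$ and $Y_0\subset Y^+$ such that $G_0$ embeds in $U$ and $G_0\to Y_0$ is a topological fiber bundle with connected fibers. The fundamental group of a fiber has finite image in $\Gamma$, hence trivial image. The principal $\Gamma$-bundle $\til U$, restricted to $G_0$, therefore descends to $Y_0$.

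We claim that it extends over $Y^+$. Let $y\in Y^+$, and let $g\in G$ lie over $y$. Cut $G$ by $n-m$ general hyperplanes through $g$. Since the fibers of $G\to Y$ have dimension $n-m$, we obtain an irreducible analytic germ $W$ through $g$ that meets $G_0$ and is finite and surjective over a small ball $B$ around $y$. We may assume that $W$ maps into a simply connected open subset of $U$, so the principal bundle is trivial on $W$. Outside a proper analytic subset of $B$, the map $W\cap G_0\to B$ is a finite covering. Hence the monodromy of the principal bundle on $B\cap Y_0$ is finite, and so it is trivial. This proves the claim.

Let $U'\to G$ be a resolution defined over $\R$, and put $M'=U'(\R)$. The morphism $U'\to U$ is proper and birational. So $M'$ is a closed manifold and $M'\to M$ has degree one modulo $2$. The principal $\Gamma$-bundles on $U'$ pulled back from $U$ and from $Y^+$ agree on a dense Zariski open set, hence everywhere. Thus $M'\to M\to B\Gamma$ factors up to homotopy through $Y^+(\R)$, which is a manifold of dimension $m<n$. This contradicts the hypothesis on the fundamental class.
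\end{proof}

\section{Holomorphic forms of slow growth}\label{slow}

In this section $Z=\til U$, and $\Gamma$ is large at $x_0\in U$. Fix a point $y_0\in\til U$ over $x_0$. Fix also an even integer $d$ such that Lemma \ref{interp} holds for $d/2$ and for $d$.

\begin{lemma}\label{base}
Let $H'\subset H_d$ be a closed subspace of finite codimension, and let $B\subset\til U$ be its set of common zeros. If $y_0\in B$, then $y_0$ is an isolated point of $B$.
\end{lemma}

\begin{proof}
We show that $B$ is an algebraic variety. Let $W\subset H_d^\ast$ be the annihilator of $H'$, and let $\PP(W)$ be the finite-dimensional space of lines in $W$. Define $\Sigma\subset X\times\PP(W)$ to be the set of pairs $(x,[\lambda])$ such that
\begin{enumerate}
\item $\lambda$ vanishes on the kernel of $H_d\to(\cE\otimes L^d)_x$, and
\item $\lambda(f_1f_2)\lambda(f_3f_4)=\lambda(f_1f_3)\lambda(f_2f_4)$ for all $f_1,\ldots,f_4\in H_{d/2}$.
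\end{enumerate}
By Lemma \ref{interp}, the kernels in (1) form a holomorphic subbundle of $X\times H_d$. So $\Sigma$ is defined locally by holomorphic equations, and it is a projective algebraic set by Chow's theorem. Let $\Sigma_U$ be its part over $U$.

For $x\in U$, condition (1) says that $\lambda(f)=\sum_{y\in Z_x}c_yf(y)$ for some $c\in\ell^2(Z_x)$. Let $y\neq y'$ be points of $Z_x$. In (2), choose $f_1=f_2$ and $f_3=f_4$ restricting on $Z_x$ to the characteristic functions of $y$ and $y'$. This gives $c_yc_{y'}=0$. Hence $\lambda$ is a multiple of the evaluation at a single point of $Z_x$, and this point lies in $B$. Conversely, every point of $B$ arises in this way. The bijection $B\to\Sigma_U$ is continuous. So is its inverse, because $c$ depends continuously on $(x,\lambda)$ and the coordinate lines of $\ell^2(Z_x)$ form a discrete set.

If $y_0$ were not isolated, $\Sigma_U$ would contain an irreducible algebraic curve through the corresponding point. This curve maps injectively and continuously into $\til U$, so its image in $U$ is not a point. Let $C_0\subset U$ be the closure of the image. A finite cover of a Zariski open subset of $C_0$ lifts to $\til U$. Hence the normalization of $C_0$ has finite fundamental group image in $\Gamma$. As $x_0\in C_0$, this contradicts largeness.
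\end{proof}

A holomorphic $n$-form on $\til U$ that is square summable on each fiber is the same as an $\ell^2\Gamma$-valued form on $U$.

\begin{prop}\label{exist}
For every $\epsilon>0$ there is a non-zero holomorphic $\ell^2\Gamma$-valued $n$-form $u$ on $U$ with $|u|=O(e^{\epsilon\rho})$.
\end{prop}

\begin{proof}
Take an integer $N\geq nd/\epsilon$, and let $H'\subset H_d$ consist of the functions vanishing to order at least $N$ at $y_0$. By Lemma \ref{base} there are $f_1,\ldots,f_l\in H'$ having an isolated common zero at $y_0$. Put
$$
\psi\,=\,\frac nN\log\sum_j|f_j|^2+\epsilon\rho\, .
$$
Then $\psi\leq2\epsilon\rho+O(1)$, and $e^{-\psi}$ is not integrable near $y_0$. Let $u_0$ be a compactly supported smooth $n$-form that is holomorphic and non-zero near $y_0$, and whose support contains no other common zero of the $f_j$. Solve $\dbar v=\dbar u_0$ by Theorem \ref{horm}. Then $v(y_0)=0$, so $u=u_0-v$ is a non-zero holomorphic form with $\int_{\til U}|u|^2e^{-2\epsilon\rho}d\mu<\infty$. Regard $u$ as an $\ell^2\Gamma$-valued form on $U$ and apply \eqref{mean}.
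\end{proof}

\section{Finite cusps of infinite covers}\label{cusps}

On an infinite cover there are functions that vanish along a given finite divisor and have poles outside a compact part of the boundary. We need the following precise form of this statement.

\begin{prop}\label{weight}
Let $Z$ be an infinite cover of $U$, and let $C$ be a finite divisor for a model $X$. Then there are functions $f_1,\ldots,f_l$ in some $H_d$, a refinement of $X$, and a finite set $\cN\ni C$ of finite divisors for that refinement, with the following properties. Write $\nu(C')=\min_j\ord_{C'}f_j$.
\begin{enumerate}
\item We have $\nu>0$ on $\cN$. A boundary divisor $C'\notin\cN$ that meets a member of $\cN$ is finite and has $\nu(C')\leq0$.
\item Every point of a member of $\cN$ is the center of a Kummer chart on which
$$
\sum_j|f_j|^2\,=\,\prod_{i\leq r}|w_i|^{2e\nu_i}\sum_j|g_j|^2\, .
$$
Here $\nu_i$ is the value of $\nu$ on $w_i=0$, the $g_j$ are holomorphic, and some $g_j$ is not identically zero on $w_1=\cdots=w_r=0$.
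\end{enumerate}
\end{prop}

\begin{proof}
Fix $d\geq n+2$ for which Lemma \ref{interp} holds. As the fibers of $Z$ are infinite, $H_d$ is infinite dimensional. Its elements are meromorphic on $Z^+$, with poles of bounded order. Since $C$ is compact, the closed subspace
$$H'\,=\,\{f\in H_d\,\mid\,\ord_Cf>0\}$$
has finite codimension, say $b$.

Let $C'$ be a boundary divisor for any refinement of $X$. Put $\nu(C')=\min_{f\in H'}\ord_{C'}f$, and let $m(C')$ be the multiplicity of the image of $C'$ in the pullback of $\sum m_iD_i$. Then $\nu\geq-dm$.

\medskip
\noindent {\bf Step 1:~} {\it Over a fixed divisor of a fixed refinement, the boundary divisors with $\nu>-(d-1)m$ have total degree at most $b$. In particular they are finite.}

Suppose not. Let $z$ be a local equation of the given divisor, and let $x\in U$ tend to a general point of it. There are then $b+1$ points $y\in Z_x$ on sheets belonging to such divisors. By the maximum principle on Kummer charts, there is an $a>-(d-1)m$ such that
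$$|f(y)|\,\leq\, C\|f\|\,|z(x)|^{a}$$
at these points, for all $f\in H'$.

Apply the right inverse of Lemma \ref{interp} to the $(b+1)$-dimensional space of vectors supported on these points. Some unit vector is sent into $H'$. For the resulting function $f$, at one of the points $y$, we have
$$|f(y)|\,\geq\, C^{-1}\|f\|\,|z(x)|^{-(d-1)m}\, .$$
The two inequalities are incompatible as $z(x)\to0$.

\medskip
\noindent {\bf Step 2:~} {\it Only finitely many finite cusps over strata of $X$ have a closed cone containing a ray with $\nu\geq-m$.}

On the closed cone of a finite cusp, $m$ extends to a positive linear function. Expand the elements of $H'$ in powers of $w_1,\ldots,w_r$ along the corresponding stratum. Then $\nu$ is the minimum of the linear forms given by the exponents that occur. Finitely many exponents suffice, by Dickson's lemma. So $\nu$ is concave and rational piecewise linear, and it is computed by finitely many elements of $H'$.

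The slice $m=1$ of the cone is a simplex with at most $n$ vertices. Suppose that $\nu(v)\geq-1$ at a point $v$ of it. The barycenter of the simplex can be written as $\frac1nv+(1-\frac1n)v'$ with $v'$ in the simplex. By concavity, the value of $\nu$ at the barycenter is at least
$$-\frac1n-\Big(1-\frac1n\Big)d\,>\,-(d-1)\, .$$
The barycentric ray depends only on the stratum of $X$. Step 1, applied to the divisor of this ray, bounds the number of such cusps over each stratum.

\medskip
\noindent {\bf Step 3:~} {\it The refinement.}

Let $\mathcal C$ be the finite set of cusps in Step 2. Choose $f_1,\ldots,f_l\in H'$ computing $\nu$ on all their cones. Subdivide the cone complex of $X$ so that, inside each cone of $\mathcal C$, the function $\nu$ is linear on every new cone. Subdivide finely enough that $\nu\geq-m$ on every such new cone having a ray with $\nu>0$. Let $\cN$ consist of the divisors given by the new rays with $\nu>0$ in the cones of $\mathcal C$. It contains $C$, and its members are finite by Step 1.

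A cusp of $X$ whose closed cone contains a ray of $\cN$ lies in a finite cusp. It is therefore finite, and belongs to $\mathcal C$. So every divisor meeting a member of $\cN$ satisfies $\nu\geq-m>-(d-1)m$, and is finite by Step 1. This gives (1).

For (2), put $g_j=f_j/\prod w_i^{e\nu_i}$. Since $\nu$ is linear on the cone of the chart, some $g_j$ has order zero along an interior ray of that cone. This means that $g_j$ does not vanish identically on the stratum.
\end{proof}

\section{Forms with non-zero periods}\label{periods}

A closed $V$-valued $n$-form on $Z$ can be integrated over classes in $H_n(Z,V^\ast)$, the homology of compact chains. The values obtained are its {\bf periods}.

\subsection{Decaying residues}

Let $S$ be a compact stratum of $Z^+$ of codimension $r\geq0$. We allow $S=Z^+$ when $Z$ is a finite cover. Let $s$ be a holomorphic $V$-valued $n$-form on $Z$. Assume that $V$ has finite monodromy around the $r$ divisors containing $S$, and that $s$ is bounded near each point of $S^\circ$. Then $s$ has a residue along $S$. In Kummer charts at points of $S^\circ$, this is the holomorphic $(n-r)$-form $\alpha$ on $S^\circ$ such that
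$$s_0\,=\,d\log w_1\wedge\cdots\wedge d\log w_r\wedge\alpha$$
is the leading term of $s$. We say that $\alpha$ {\bf decays} if its logarithmic norm is $O(\prod|z_j|^\delta)$ for some $\delta>0$, where the $z_j$ are local equations of the boundary of $S^\circ$.

\begin{lemma}\label{cycle}
If $\alpha$ is non-zero and decays, then $s$ has a non-zero period.
\end{lemma}

\begin{proof}
The cusp of $S$ is homotopy equivalent to a finite cover $\mathcal T$ of the unit normal torus bundle over the open stratum of $X$ below $S^\circ$. The form $s_0$ is defined on the punctured normal bundle and restricts to a closed form on $\mathcal T$. Push a compact cycle of $\mathcal T$ into the cusp and let the radii of the tori tend to zero. The integral of $s$ does not change, and it converges to the integral of $s_0$. So it suffices to find a period of $s_0$.

The Hermitian product makes $\overline\alpha$ a closed $V^\ast$-valued form on $\mathcal T$. Wedging with $\overline\alpha$ and integrating defines a closed current $T$ of dimension $n$. The number $T(s_0)$ is a non-zero multiple of the squared $L^2$ norm of $\alpha$, so it is finite and non-zero.

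It remains to make the support compact. The manifold $\mathcal T$ is the interior of a compact manifold with corners. Give it a metric with product cylindrical ends, with coordinates $t_j$ comparable to $-\log|z_j|$ along the ends. In this metric $s_0$ is bounded and the density of $T$ decays exponentially in $\sum t_j$.

Let $R$ be the retraction onto a compact core that truncates each $t_j$. The linear homotopy from the identity to $R$ is uniformly Lipschitz at each time, and its tracks have length $O(\sum t_j)$. Parallel transport in $V$ is isometric. Hence $T-R_\ast T$ is the boundary of a current of finite mass. Since $s_0$ is closed and bounded, a cutoff argument gives $(R_\ast T)(s_0)=T(s_0)\neq0$. The current $R_\ast T$ is closed and compactly supported, so it defines the required homology class.
\end{proof}

\subsection{Making boundary loops central}

\begin{theorem}\label{period}
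Suppose that $\Gamma$ is torsion-free, has finite cohomological dimension, and is large at some point of $U$. Then there are a subgroup $\Lambda\subset\Gamma$, a unitary representation $V$ of $\Lambda$, and a holomorphic $V$-valued $n$-form $s$ on $Z_\Lambda$ with a non-zero period. If $\Lambda$ has finite index, then $s$ can be taken to be bounded.
\end{theorem}

The proof occupies the rest of this section. Consider pairs $(\Lambda,A)$, where $A$ is a finitely generated central subgroup of $\Lambda$. A finite divisor $C$ of $Z_\Lambda^+$ is called {\bf central} if some positive power of $\mu_C$ lies in $A$.

\begin{defn}
The pair $(\Lambda,A)$ is {\bf admissible} if there are closed $\Lambda$-invariant subspaces $V_k\subset\ell^2\Gamma$ and non-zero holomorphic $V_k$-valued $n$-forms $u_k$ on $Z_\Lambda$, $k\geq 1$, such that
\begin{enumerate}
\item[(a)] every element of $A$ acts on $V_k$ by operators tending to the identity in norm,
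\item[(b)] $|u_k|=O(e^{\epsilon_k\rho})$ for a sequence $\epsilon_k\to0$, and
\item[(c)] if $\Lambda$ has infinite index, then $\ord_Cu_k\to0$ for some central finite divisor $C$ of some refinement.
\end{enumerate}
\end{defn}

The pair $(\Gamma,\{1\})$ is admissible by Proposition \ref{exist}. The rank of $A$ is at most the cohomological dimension of $\Gamma$. Fix an admissible pair in which $A$ has {\it maximal rank}, together with its forms $u_k$, and write $Z=Z_\Lambda$.

\begin{lemma}\label{noncentral}
If $C'$ is a non-central finite divisor for any refinement, then $\liminf_k\ord_{C'}u_k>0$.
\end{lemma}

\begin{proof}
Otherwise, by (b), we have $\ord_{C'}u_k\to0$ along a subsequence. Put
$$\Lambda'=\langle A,\Lambda_{C'}\rangle,\qquad A'=\langle A,\mu_{C'}\rangle\, .$$
Then $A'$ is central in $\Lambda'$ and has larger rank than $A$. The cusp of $C'$ lifts isomorphically to $Z_{\Lambda'}$, where it defines a central finite divisor.

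Choose $\eta_k\to0$ such that $(\epsilon_k+|\ord_{C'}u_k|)/\eta_k\to0$. Let $V_k'\subset V_k$ be the spectral subspace of $\mu_{C'}$ for the arc $\{\exp(2\pi\sqrt{-1}\,t)\,\mid\,|t|\leq\eta_k\}$. It is $\Lambda'$-invariant. On $Z_{\Lambda'}$ write $u_k=u_k'+u_k''$, with $u_k'$ valued in $V_k'$ and $u_k''$ valued in its orthogonal complement.

Let $w$ be a local equation of $C'$ at a general point. On the orthogonal complement, the logarithm of the monodromy can be chosen with spectrum in $[\eta_k,1-\eta_k]$. By (b) we have $|u_k''|=O(|w|^{-\eta_k/2})$ for large $k$. Now \eqref{window}, with $c=-\eta_k/2$, shows that the coefficient $h$ of $u_k''$ is holomorphic. Hence $|u_k''|=O(|w|^{\eta_k})$. It follows that $\ord_{C'}u_k'=\ord_{C'}u_k$ for large $k$. Thus $(\Lambda',A')$ is admissible, contradicting maximality.
\end{proof}

\subsection{The limiting residue}\label{limit}

We define a compact set $E\subset Z^+$ as follows.
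\begin{itemize}
\item If $\Lambda$ has finite index, put $E=Z^+$.
\item If $\Lambda$ has infinite index, apply Proposition \ref{weight} to the divisor $C$ in (c). Work on the refinement that it provides, and let $E$ be the union of the central members of $\cN$.
\end{itemize}
In both cases the boundary divisors meeting $E$ are finite, and there are finitely many of them.

Cover $E$ by finitely many small Kummer charts centered at points of $E$, all with the same exponent $e$. We take each chart relatively compact in a larger one that meets only the boundary divisors through its center. We take $e$ so divisible that the coordinate loops around central divisors lie in $A$.

Write $u_k=w^{A_k}h_k$ as in \eqref{frame}, choosing the logarithms $A_{k,i}$ in the following way.
\begin{itemize}
\item For a central divisor, choose $A_{k,i}$ with $\|A_{k,i}\|\to0$. This is possible by (a).
\item For a non-central divisor, choose $A_{k,i}$ with spectral measure in $[\delta,1+\delta)$. Here $\delta\in(0,1)$ is fixed so that $|u_k|=O(|w_i|^\delta)$ along all these divisors for large $k$. This is possible by Lemma \ref{noncentral}.
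\end{itemize}
By \eqref{window} and (b), the functions $h_k$ are holomorphic on the charts for large $k$. Two such frames differ, on an overlap, by flat unitary operators, a scalar unit, and powers of units with exponents $A_{k,i}$. The transition functions and their inverses are therefore bounded independently of $k$.

The restriction of $h_k$ to $E$ is not zero for large $k$. This is clear if $E=Z^+$. In the other case, if $h_k$ vanished on $C$, then $\ord_Cu_k$ would be at least $(1-o(1))/e$, contrary to (c).

Rescale $u_k$ so that the maximum of $|h_k|$ on $E$, over the closures of the small charts, is $1$. Then $h_k|_E$ is uniformly bounded, and so equicontinuous, on slightly larger charts. Hence the limit $h$ of the $h_k|_E$ is not identically zero. It takes values in the ultraproduct $V$ of the $V_k$, on which $A$ acts trivially. The limiting exponent is $0$ along a central divisor, and has spectrum in $[\delta,1+\delta]$ along a non-central one.

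Consider the strata of $Z^+$ that are contained in $E$ and are cut out by central divisors, including $Z^+$ itself when $E=Z^+$. Let $S$ be minimal among those on which $h$ is not identically zero. The restriction of $h$ to $S$, multiplied by the factors $w_j^{A_j}$ of the divisors not containing $S$, defines a non-zero holomorphic form $\alpha$ of top degree on $S^\circ$. Along a central divisor not containing $S$, the function $h|_S$ vanishes by minimality. Along a non-central divisor the exponent is at least $\delta$. Therefore $\alpha$ decays.

By Lemma \ref{cycle}, it remains to find a holomorphic $V$-valued $n$-form on $Z$ with residue $\alpha$ along $S$.

\subsection{End of the proof of Theorem \ref{period}}

\mbox{}

\medskip
\noindent {\bf Case 1:~} $\Lambda$ has finite index. The $u_k$ are then locally uniformly bounded on $Z$. Their limit $s=w^Ah$ is bounded and has residue $\alpha$ along $S$.

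\medskip
\noindent {\bf Case 2:~} $\Lambda$ has infinite index. The normalization now controls $u_k$ only along $E$. We replace $u_k$ by a form that agrees with it along $E$ and is controlled on all of $Z$. In what follows, constants are independent of $k$.

On a chart in which $E=\{w_1\cdots w_a=0\}$, let $R_i$ denote the substitution $w_i=0$, and put
$$
h_k^\flat\,=\,h_k-\prod_{i\leq a}(1-R_i)h_k\, .
$$
This holomorphic function agrees with $h_k$ on $E$. It is a signed sum of restrictions of $h_k$ to strata of $E$, so it is uniformly bounded. The operation commutes with the finite group of the chart. Thus $w^{A_k}h_k^\flat$ defines a holomorphic form on the corresponding open subset of $Z$.

Patch these local forms with fixed cutoff functions that are compactly supported in the charts, have sum $1$ near $E$, and have bounded gradient with respect to $\omega$. We obtain a smooth $V_k$-valued $n$-form $u_k^\flat$ on $Z$. On an overlap, the coefficient of the difference of two local forms is bounded, holomorphic and zero on $E$. By the Schwarz lemma,
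\begin{equation}\label{data}
|\dbar u_k^\flat|\,\leq\,C\prod_i|w_i|^{\beta_i},\qquad
\beta_i=\begin{cases}
1-o(1)&\text{for a component of }E,\\
\delta&\text{for a non-central divisor},\\
-o(1)&\text{for any other divisor}.
\end{cases}
\end{equation}

Let $f_1,\ldots,f_l$ be the functions of Proposition \ref{weight}, and put
$$\psi\,=\,\log\sum_j|f_j|^2+\eta\rho\, .$$
Here $\rho$ and the multiplicities $m_i$ belong to the refined model, and $\eta>0$ is so small that $\nu>\eta m$ on $\cN$. Then $\sqrt{-1}\,\partial\dbar\psi\geq\eta\,\omega$ and $\psi\leq C\rho$. For $\tau>0$, on each chart, $e^{-\tau\psi}$ is comparable to
$$
\prod_i|w_i|^{-2\tau\kappa_i}\Big(\sum_j|g_j|^2\Big)^{-\tau},\qquad \kappa_i=e(\nu_i-\eta m_i)\, .
$$
By Proposition \ref{weight}(1), we have $\kappa_i>0$ for the components of $E$, and $\kappa_i<0$ for the other central divisors in the chart.

Fix $\tau$ small. In each of the three cases of \eqref{data}, the number $\beta_i-\tau\kappa_i$ is then bounded below by a positive constant for large $k$. Moreover, some $g_j$ does not vanish identically on $w=0$. By the Weierstrass preparation theorem, the integral of $|g_j|^{-2\tau}$ over the variables $z_{r+1},\ldots,z_n$ is bounded uniformly in $w$, provided the charts and $\tau$ were chosen small enough. (If $r=n$, then $g_j$ is a unit.) Consequently,
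$$\int_Z|\dbar u_k^\flat|^2e^{-\tau\psi}d\mu\,\leq\,C\, .$$
Theorem \ref{horm} gives $V_k$-valued forms $v_k$ with
\begin{equation}\label{sol}
\dbar v_k=\dbar u_k^\flat,\qquad \int_Z|v_k|^2e^{-\tau\psi}d\mu\,\leq\,C\, .
\end{equation}

The forms $s_k=u_k^\flat-v_k$ are holomorphic on $Z$. Since $\psi\leq C\rho$, the estimates \eqref{sol} and \eqref{mean} give $|s_k|\leq Ce^{C_1\tau\rho}$, with $C_1$ independent of $\tau$. We may assume $\tau$ so small that this bound is $O(\prod|w_i|^{-1/2})$ on the charts. Away from the non-central divisors, \eqref{window} then shows that $s_k=w^{A_k}\widehat h_k$ with $\widehat h_k$ holomorphic across the central divisors. By the Cauchy formula, the $\widehat h_k$ are locally uniformly bounded there.

We claim that $\widehat h_k=h_k$ on $E$ for large $k$. If they differed at a general point of a component $w_i=0$ of $E$, then near that point we would have
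$$|v_k|\,\geq\, c_k|w_i|^{\|A_{k,i}\|}$$
for some $c_k>0$. Once $\|A_{k,i}\|<\tau\kappa_i$, this makes the integral in \eqref{sol} diverge. The claim follows.

The limit $s$ of the $s_k$ is thus a holomorphic $V$-valued $n$-form on $Z$. It is bounded near each point of $S^\circ$, and its residue along $S$ is $\alpha$. This completes the proof of Theorem \ref{period}. \qed

\section{Classification of aspherical manifolds with good complexification}

\subsection{Affine varieties of the homotopy type of a closed manifold}

For a character $\xi$ of the fundamental group of an algebraic torus $T$, let $L_\xi$ be the corresponding local system.

\begin{theorem}[\cite{gl}; see also \cite{lmw}]\label{gabber}
Let $\cQ$ be a simple perverse sheaf on $T$.
\begin{enumerate}
\item For general $\xi$ we have $H^j(T,\cQ\otimes L_\xi)=0$ for $j\neq0$, and $\dim H^0(T,\cQ\otimes L_\xi)=\chi(T,\cQ)$.
\item If $\chi(T,\cQ)=0$, then $\cQ\cong L_{\xi_0}\otimes q^\ast\cQ'[1]$ for a character $\xi_0$, a quotient torus $q:T\to T'$ with kernel $\C^\ast$, and a simple perverse sheaf $\cQ'$ on $T'$.
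\end{enumerate}
\end{theorem}

\begin{lemma}\label{iso}
Suppose that $U$ is homotopy equivalent to a closed orientable $n$-manifold. Then every dominant morphism $a:U\to T=(\C^\ast)^n$ that is surjective on fundamental groups is an isomorphism.
\end{lemma}

\begin{proof}
Put $\cP={}^p{\mathcal H}^0(Ra_\ast\C_U[n])$. By Artin's vanishing theorem, both $Ra_\ast$ and $R\Gamma(T,-)$ are right exact for the perverse $t$-structure. Hence
$$H^0(T,\cP\otimes L_\xi)\,=\,H^n(U,a^\ast L_\xi)\, ,$$
and this vanishes for $\xi\neq1$ by Poincar\'e duality.

Let $\cQ$ be a simple quotient of $\cP$. By right exactness, $H^0(T,\cQ\otimes L_\xi)=0$ for $\xi\neq1$. Iterating Theorem \ref{gabber}(2), we can write $\cQ=L_{\xi_0}\otimes q^\ast\cQ'[n-\dim T']$ for a quotient $q:T\to T'$ with connected kernel and with $\chi(T',\cQ')>0$. By Theorem \ref{gabber}(1) and the K\"unneth formula,
$$H^0(T,\cQ\otimes L_{\xi_0}^{-1}\otimes q^\ast L_{\xi'})\,\neq\,0$$
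for a general character $\xi'$ of $\pi_1(T')$. So $T'$ is a point and $\xi_0=1$. Thus {\it every simple quotient of $\cP$ is the constant sheaf} $\C_T[n]$.

Let $j:T_0\to T$ be the complement of a divisor such that $a$ is finite \'etale over $T_0$. Then $j^\ast\cP=\C[n]\oplus{\mathcal L}[n]$, where the semisimple local system $\mathcal L$ has no trivial summand. If ${\mathcal L}\neq0$, the image of $\cP\to Rj_\ast{\mathcal L}[n]$ is a non-zero quotient of $\cP$ with no constant composition factor. This is impossible, so $a$ is birational.

Suppose that the image of $a$ misses the generic point of a divisor $\Delta\subset T$. Then $\cP\to Rj_\ast\C[n]$ is an isomorphism near that point. The image of $\cP$ in $Rj_\ast\C[n]/\C_T[n]$ is a non-zero quotient supported in $T\setminus T_0$, which is again impossible. Therefore $a^{-1}$ is regular outside a subset of codimension two. Since $U$ is affine, $a^{-1}$ is regular everywhere.
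\end{proof}

\begin{theorem}\label{torus}
Suppose that $U$ is homotopy equivalent to a closed $n$-manifold $M$, and that $\pi_1(U)$ has a torsion-free quotient $\Gamma$ of finite cohomological dimension that is large at some point. Then a finite \'etale cover of $U$ is isomorphic to $(\C^\ast)^n$.
\end{theorem}

\begin{proof}
The hypotheses pass to finite covers, with $\Gamma$ replaced by a subgroup of finite index. So we may assume that $M$ is orientable. Take $\Lambda$, $V$ and $s$ from Theorem \ref{period}. The cover $Z_\Lambda$ is homotopy equivalent to a connected cover $M_\Lambda$ of $M$, and $H_n(M_\Lambda,V^\ast)\neq0$. Hence $M_\Lambda$ is compact. Thus $\Lambda$ has finite index and $s$ is bounded.

Every class in $H_n(M_\Lambda,V^\ast)$ has the form $[M_\Lambda]\otimes\lambda$ with $\lambda\in V^\ast$ invariant. For a suitable $\lambda$, the scalar form $\lambda(s)$ has logarithmic poles and a non-zero class in $H^n(Z_\Lambda,\C)$. This space is one-dimensional. Its mixed Hodge structure has $F^n\neq0$, so it is of type $(n,n)$.

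By \cite{del}, a class with non-zero image in weight $2n$ has a non-zero $n$-fold residue at some point where $n$ boundary divisors of a normal crossing compactification meet. The small real $n$-torus around that point is then non-zero in $H_n(Z_\Lambda,{\mathbb Q})$. We obtain a map $(S^1)^n\to M_\Lambda$ of non-zero degree, and the image of $\Z^n$ has finite index in $\pi_1(M_\Lambda)$.

After passing to a further finite cover, we may therefore assume that $\pi_1(U)$ is a quotient of $\Z^n$. Let $a:U\to G$ be the quasi-Albanese map. Here $G$ is an extension of an abelian variety of dimension $g$ by $(\C^\ast)^t$, and $2g+t=b_1(U)\leq n$. A curve in a fiber of $a$ has finite fundamental group image in the abelian group $\pi_1(U)$. By largeness, some fiber of $a$ has an isolated point, so $g+t\geq n$. Hence $g=0$, $t=n$, and $a$ is dominant. Lemma \ref{iso} finishes the proof.
\end{proof}

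\begin{rmk}
The largeness hypothesis cannot be dropped. The complement of an ample section in a ruled surface over a curve of genus two is an affine surface. It is homotopy equivalent to a closed aspherical $2$-manifold.
\end{rmk}

\subsection{The classification}

\begin{theorem}\label{flat}
Let $M$ be a closed $n$-manifold that is aspherical or, more generally, admits a map of odd degree to a closed aspherical $n$-manifold. The following are equivalent.
\begin{enumerate}
\item $M$ admits a good complexification.
\item $M$ admits a flat metric.
\item $M$ admits a metric of non-negative sectional curvature.
\end{enumerate}
When these hold, the good complexification is unique up to isomorphism over $\R$. It is the quotient of $(\C^\ast)^n$, with conjugation $t_j\mapsto1/\overline{t_j}$, by a finite group acting freely.
\end{theorem}

\begin{proof}
Let $M\to N$ be a map of odd degree with $N$ aspherical, and let $\Gamma\subset\pi_1(N)$ be the image of $\pi_1(M)$. Then $\Gamma$ is torsion-free and has cohomological dimension at most $n$. The map lifts to the cover $B\Gamma$ of $N$, so the class of $M$ in $H_n(\Gamma,\Z/2\Z)$ is non-zero. In particular the cohomological dimension is exactly $n$.

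Assume (1), and let $U$ be a good complexification. By Proposition \ref{large} and Theorem \ref{torus}, we have $U=(\C^\ast)^n/F$ for a finite group $F$ acting freely. The conjugation lifts to an involution $\sigma$ of $(\C^\ast)^n$ whose fixed set is the preimage of $M$, and $\sigma$ acts trivially on $H_1$. So for each coordinate $t_j$, the regular unit $\overline{t_j\circ\sigma}$ equals $c_j/t_j$ for a constant $c_j$. Evaluating at a fixed point shows that $c_j>0$. After rescaling, $c_j=1$, and the preimage of $M$ is $(S^1)^n$.

Every automorphism of the variety $(\C^\ast)^n$ is a monomial map followed by a translation. Hence $F$ acts on $(S^1)^n$ by affine maps. Averaging a translation-invariant metric over $F$ gives a flat metric on $M$. This proves (2), and shows that $U$ has the stated form.

Conversely, by Bieberbach's theorems a flat manifold is $(S^1)^n/F$ for a free affine action of a finite group $F$. The complexified action on $(\C^\ast)^n=(S^1)^n\times\R^n$ is free, and the quotient is a good complexification. Any two flat structures on $M$ are affinely equivalent. An affine equivalence lifts to torus covers and complexifies, which proves uniqueness.

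Clearly (2) implies (3). Assume (3). By \cite{cg}, the universal cover of $M$ is isometric to $K\times\R^b$ with $K$ compact, and $\pi_1(M)$ is virtually $\Z^b$. Its torsion-free quotient $\Gamma$ has cohomological dimension $n$. So $b=n$, and $M$ is flat.
\end{proof}

\subsection{Consequences}

\begin{cor}
None of the following admits a good complexification.
\begin{enumerate}
\item A closed manifold of dimension at least two with negative sectional curvature.
\item A closed aspherical manifold whose fundamental group is not virtually abelian.
\item The connected sum of a manifold in {\rm (1)} or {\rm (2)} with any closed manifold.
\item A smooth manifold that is homeomorphic, but not diffeomorphic, to a flat manifold.
\end{enumerate}
\end{cor}

\begin{proof}
Each of these maps with degree one modulo $2$ to a closed aspherical manifold, so Theorem \ref{flat} applies. In (1)--(3) the fundamental group is not virtually abelian, so the manifold is not flat. In (4), a flat metric would contradict Bieberbach's theorem that closed flat manifolds with isomorphic fundamental groups are diffeomorphic.
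\end{proof}

\begin{rmk}
For $n=3$, Theorem \ref{flat} recovers the aspherical part of the classification in \cite{bm}. The hyperbolic, graph, Sol, Nil and Seifert cases are treated by a single argument, and neither geometrization nor the virtual Haken theorem is used.
\end{rmk}

We have not proved the analogue of the Cheeger--Gromoll theorem for arbitrary manifolds with good complexification. When the Shafarevich map has positive-dimensional fibers, the forms of Proposition \ref{exist} need not exist; $S^1\times S^2$ is an example. One would have to replace holomorphic $n$-forms by classes of other Hodge types in Section \ref{periods}.

\begin{qn}
Let $M$ be a closed manifold with a good complexification. Is $\pi_1(M)$ virtually abelian?
\end{qn}

\end{document}
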